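\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\vfi}{\varphi}
\newcommand{\ov}{\overline}
\renewcommand{\epsilon}{\varepsilon}

\title[Large deviations on Teichm\"uller disks]{Large Deviations on Almost Every Teichm\"uller Disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact large deviation rates for the Teichm\"uller flow on a typical individual flat surface. For almost every surface in a stratum of abelian differentials, or in any affine invariant submanifold, the time averages in a random direction satisfy a large deviation principle. The rate is the entropy deficit $I$ as long as $I\le2$, and deviations with $I>2$ do not occur in any direction. The directions with average $\alpha$ form a set of Hausdorff dimension $1-I(\alpha)/2$. The main step is a dimension formula for non-conformal horseshoes. It combines the Ledrappier--Young formula with the radial projection theorem of Orponen--Shmerkin--Wang and Ren.
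\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Teichm\"uller flow}

Fix a genus $g\ge2$ and a connected component $\HH$ of a stratum of abelian differentials of area one. Write $x$ and $y$ for the real and imaginary parts of the relative periods of a surface. In these local coordinates the Teichm\"uller flow, the horocycle flow and the rotations act by
\begin{gather*}
g_t(x,y)=(e^tx,e^{-t}y),\qquad u_s(x,y)=(x+sy,y),\\
r_\theta(x,y)=(x\cos\theta+y\sin\theta,\ y\cos\theta-x\sin\theta).
\end{gather*}

Throughout, $M\subset\HH$ is an affine invariant submanifold, that is, an $SL(2,\RR)$-orbit closure \cite{EM,EMM}. The cone over $M$ is locally modelled on $V\times V$, where $V$ is a subspace of the real relative cohomology. Lebesgue measure on $V\times V$ induces an ergodic invariant probability measure $\mu$ on $M$. We put $h=\dim V$. The main example is $M=\HH$, where $\mu$ is the Masur--Veech measure and $h$ is its entropy. Strata of quadratic differentials are included through orientation double covers.

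Let $\vfi:M\to\RR$ be continuous with a finite limit at infinity, and set
$$
A_T(X)=\frac1T\int_0^T\vfi(g_tX)\,dt .
$$
Chaika and Eskin \cite{CE} proved that if the orbit of $X$ is dense in $M$, then $A_T(r_\theta X)\to\mu(\vfi)$ for almost every $\theta$. We ask how many directions deviate from this limit.

Athreya \cite{Ath} proved exponential bounds, on each Teichm\"uller disk, for the time spent outside a large compact set. Ara\'ujo and Bufetov \cite{AB}, following the method of Young \cite{Yo}, treated general H\"older observables and showed that the Masur--Veech measure of the deviation set decays exponentially. Their upper and lower rates for suspension flows do not match. The theory for non-compact symbolic models has since been developed further; see \cite{IRV,IJV}. On individual disks, Al-Saqban, Apisa, Erchenko, Khalil, Mirzadeh and Uyanik \cite{AAE} proved that the directions with a given deviation have Hausdorff dimension less than one. These works do not identify the rate or the dimension on a disk. Exact dimensions on typical disks are known for a different exceptional set, that of non-uniquely ergodic directions, in several families of strata \cite{AC,CM,Wei}.

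In this paper we compute both the rate and the dimension, for almost every surface.

\subsection{Deviations on a single disk}

Let $\cE$ be the set of ergodic $g_t$-invariant probability measures with compact support in $M$, and let $h(\nu)$ denote entropy. By Ruelle's inequality, $h(\nu)\le h$. Define the lower semicontinuous function
\begin{equation}\label{eq:I}
I(\alpha)=\lim_{\epsilon\to0}\ \inf\big\{h-h(\nu):\ \nu\in\cE,\ |\nu(\vfi)-\alpha|<\epsilon\big\}.
\end{equation}
We write $|\cdot|$ for Lebesgue measure on the circle or the line, and $\dim$ for Hausdorff dimension.

\begin{maintheorem}\label{thm:A}
The function $I$ is convex and vanishes at $\mu(\vfi)$. For $\mu$-almost every $X$ the following statements hold.
\begin{enumerate}
\item For every closed set $F\subset\RR$,
$$
\limsup_{T\to+\infty}\frac1T\log\big|\{\theta:A_T(r_\theta X)\in F\}\big|\le-\inf_FI .
$$
If $\inf_FI>2$, then this set of directions is empty for all large $T$.
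\item For every open set $G\subset\RR$ with $\inf_GI<2$,
$$
\liminf_{T\to+\infty}\frac1T\log\big|\{\theta:A_T(r_\theta X)\in G\}\big|\ge-\inf_GI .
$$
\end{enumerate}
Thus the averages $A_T(r_\theta X)$ satisfy the large deviation principle, with rate function equal to $I$ on $\{I\le2\}$ and to $+\infty$ elsewhere.
\end{maintheorem}

The cut-off has a simple meaning. Up to time $T$ the circle of directions consists of about $e^{2T}$ distinguishable arcs, so it cannot contain an event much rarer than $e^{-2T}$. The theorem says that on a typical surface this is the only obstruction.

\begin{maintheorem}\label{thm:B}
\begin{enumerate}
\item For $\mu$-almost every $X$ and every open set $G$ with $\inf_GI<2$, the set of $\theta$ for which $A_T(r_\theta X)$ has a limit point in $G$ has dimension $1-\frac12\inf_GI$. So does the set of $\theta$ for which $A_T(r_\theta X)$ converges to a point of $G$.
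\item Let $\alpha$ be an interior point of $\{I<2\}$. Then for $\mu$-almost every $X$,
$$
\dim\{\theta:A_T(r_\theta X)\to\alpha\}=1-\tfrac12I(\alpha).
$$
Moreover, the set $\{X\in M:A_T(X)\to\alpha\}$ has Hausdorff codimension $\frac12I(\alpha)$ in $M$.
\end{enumerate}
\end{maintheorem}

Together with \cite[Theorem 1.1]{AAE}, item (1) shows that $\mu(\vfi)$ is the only zero of $I$. Our results have two restrictions. They concern almost every surface, and we do not know whether they hold for every surface with dense orbit. Also, although no H\"older condition is needed, we assume that $\vfi$ has a limit at infinity, which \cite{AB} does not.

\subsection{Symbolic coding}

Upper bounds pass from $\mu$ to almost every disk by the Borel--Cantelli lemma. Lower bounds do not, because the deviation set might be carried by an exponentially small proportion of the disks. Excluding this is the main task.

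We use horseshoes, which are constructed in Section~\ref{sec:horse}. Each is given by two open convex cones $U,S\subset V$ and a finite set $\cL$ of monodromy transformations. The cones $\gamma\ov U$, $\gamma\in\cL$, are disjoint subsets of $U$, and the cones $\gamma^{-1}\ov S$ are disjoint subsets of $S$. (Closures are taken in $V\setminus\{0\}$.) We call the horseshoe \emph{spanning} if no hyperplane of $V$ meets all the $\gamma\ov U$, and none meets all the $\gamma^{-1}\ov S$.

Let $p$ be a probability vector on $\cL$, and let $\gamma_i$, $i\in\mathbb Z$, be independent with law $p$. Denote by $m^u$ and $m^s$ the laws, on the projective space $\PP V$, of the rays
$$
\bigcap_{k\ge0}\gamma_0\cdots\gamma_k\ov U
\qquad\text{and}\qquad
\bigcap_{k\ge1}\gamma_{-1}^{-1}\cdots\gamma_{-k}^{-1}\ov S .
$$
The suspension of $m^u\times m^s$ is a measure $\nu_p\in\cE$.

\begin{maintheorem}\label{thm:C}
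Assume that the horseshoe is spanning, that all entries of $p$ are positive, and that $\Delta=h-h(\nu_p)<2$. Then $m^u$ and $m^s$ are exact dimensional, of dimension $h-1-\Delta/2$.
\end{maintheorem}

In other words, all the missing entropy is taken from the horocycle direction, which is the most expanded one. Theorem~\ref{thm:C} is an instance of the principle, going back to Falconer \cite{Fal}, that dimension should equal Lyapunov dimension. The use of the Ledrappier--Young formula together with a projection theorem is familiar for planar self-affine measures \cite{Bar,FK,BHR} and for stationary measures on the projective plane \cite{LPX}. Here $V$ has arbitrary dimension, and we rely on the following observation.

On the unstable leaf with imaginary part $y$, the horocycles are the projective lines through $[y]$. Hence the measure transverse to the horocycles is the \emph{radial projection} of $m^u$ from a point typical for $m^s$. Reversing time exchanges the two measures. The radial projection theorem \cite{OSW,Ren} bounds both transverse dimensions from below by $\min\{\dim m^u,\dim m^s,h-2\}$. The fibres carry positive dimension, so this minimum must be $h-2$.

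\subsection{Organization of the paper}

Section~\ref{sec:horse} constructs the horseshoes, in the spirit of Katok \cite{Kat}. Section~\ref{sec:dim} proves Theorem~\ref{thm:C}. In Section~\ref{sec:disk} we prove the upper and lower bounds on a disk and deduce Theorems~\ref{thm:A} and~\ref{thm:B}. The passage from unstable leaves to disks uses Marstrand slicing, as in \cite{AC}.

\section{Horseshoes for the Teichm\"uller flow}\label{sec:horse}

\subsection{Hyperbolicity}

Subtracting a constant, we assume that $\vfi$ vanishes at infinity. We pass to a finite cover and resolve self-intersections, so that $M$ becomes a manifold. This changes neither the averages nor the function $I$.

Let $\widetilde M$ be the universal cover of $M$ and $\Gamma$ the deck group. The group $\Gamma$ acts on $V$ with determinant $\pm1$, and it preserves the skew form $\Omega$ for which $\Omega(x,y)$ is the area. We also allow surfaces of arbitrary area, and extend $\vfi$ to them by scale invariance.

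The norm of Avila, Gou\"ezel and Yoccoz is $\|v\|_X=\sup_\xi|v(\xi)|/|X(\xi)|$. Here $\xi$ runs over the saddle connections of $X$, and $X(\xi)\in\mathbb C$ is the holonomy. Let $d$ be the associated distance. We use the following facts from \cite[\S2.2]{AGY} and \cite[\S\S4--5]{AG}. The third rests on the work of Forni \cite{For}.
\begin{itemize}
\item[(H1)] The distance $d$ is complete. There is $r_0>0$ such that, for every $X$, the points $X+(v,w)$ with $\|v\|_X,\|w\|_X<r_0$ form a period chart containing a ball of fixed radius about $X$. On this chart the norm varies by a factor at most $2$.
\item[(H2)] For $v\in V$, the function $e^t\|v\|_{g_tX}$ is nondecreasing in $t$, and $e^{-t}\|v\|_{g_tX}$ is nonincreasing.
\item[(H3)] For every compact $K\subset M$ and $\epsilon>0$ there is $L$ with the following property. Suppose that the orbit segment from $X=(x,y)$ to $g_tX$ has endpoints over $K$ and spends time at least $L$ over $K$. Then
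\begin{align*}
\|v\|_X&\le\epsilon\, e^t\|v\|_{g_tX}&&\text{if }\Omega(v,y)=0,\\
e^{-t}\|v\|_{g_tX}&\le\epsilon\|v\|_X&&\text{if }\Omega(x,v)=0.
\end{align*}
\end{itemize}
By (H1), $\vfi$ is uniformly continuous for $d$. By (H1) and (H2), if $e^T\|v\|_{g_TX}$ and $\|w\|_X$ are at most $r<r_0$, then
\begin{equation}\label{eq:shadow}
d\big(g_t(X+(v,w)),g_tX\big)\le4r\qquad\text{for }0\le t\le T.
\end{equation}

\begin{lemma}\label{le:product}
For every compact $K\subset M$ there is $C$ such that the following holds for all small $r$.
\begin{enumerate}
\item If one orbit segment in $\widetilde M$ ends over $K$, within distance $r$ of the start of another, then some orbit segment follows the first and then the second within distance $Cr$.
\item Two orbit segments of the same length in $\widetilde M$, with endpoints over $K$, stay $Cr$-close if their initial points are $r$-close and their final points are $r$-close.
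\end{enumerate}
Moreover, in a small period chart, the existence and the value of $\lim A_T(x,y)$ do not depend on $y$.
\end{lemma}

\begin{proof}
(1) Let $(x,y)$ be the end of the first segment and $(x',y')$ the start of the second. By \eqref{eq:shadow}, the nearby surface $(x',y)$ follows the first segment backwards and the second forwards. Rescaling it to area one moves it by at most $Cr$.

(2) Let $X=(x,y)$ and $X'=(x',y')$ be the initial points, let $T$ be the length, and put $W=(x',y)$. By \eqref{eq:shadow}, the orbit of $W$ stays close to that of $X'$. Hence $g_TW$ is close to $g_TX$, and these two surfaces have the same imaginary part. Applying \eqref{eq:shadow} again, the orbit of $W$ stays close to that of $X$ on $[0,T]$.

For the last statement compare $(x,y)$ with $(x,y')$. Multiplying $y'$ by a scalar only shifts time and changes the area, so we may assume $\Omega(x,y'-y)=0$. If the first orbit spends infinite time in some compact set, the two orbits are asymptotic by (H2) and (H3). Otherwise, since they stay a bounded distance apart, both averages tend to $0$.
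\end{proof}

\subsection{Loops}

For a surface $X=(x,y)$ of area one, define the cones
\begin{align*}
U(X,r)&=\{c(x+v):\ c>0,\ \Omega(v,y)=0,\ \|v\|_X<r\},\\
S(X,r)&=\{c(y+v):\ c>0,\ \Omega(x,v)=0,\ \|v\|_X<r\}.
\end{align*}
In the situation of (H3) we have
\begin{equation}\label{eq:contract}
U(g_tX,r)\subset U(X,\epsilon r),\qquad S(X,r)\subset S(g_tX,\epsilon r).
\end{equation}

Fix $Z=(x_0,y_0)\in\widetilde M$, and let $K_0\subset M$ be the image of the closed unit ball about $Z$. There is $C_1\ge2$ such that $U(X',r)\subset U(X,C_1r)$ and $S(X',r)\subset S(X,C_1r)$ whenever $r$ is small, $X,X'$ are near $Z$, and $d(X,X')\le r$. Let $L$ be given by (H3) for $K_0$ and $\epsilon=1/(2C_1^2)$.

Given a small $\rho>0$, put $U=U(Z,\rho)$ and $S=S(Z,\rho)$. Constants in $O(\rho)$ will depend only on $Z$. Let $\Sigma$ be the set of surfaces $(x,y)$ of area one near $Z$ with $x\in\ov U$, $y\in\ov S$ and $\Omega(x,y_0)=1$. It is a local cross-section, which we identify with $\PP\ov U\times\PP\ov S$.

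We call $\gamma\in\Gamma$ a \emph{loop of length $T$} if there is $X\in\widetilde M$ with
$$
d(X,Z)<\frac\rho{2C_1},\qquad d(g_TX,\gamma Z)<\frac\rho{2C_1},
$$
whose orbit spends time at least $L$ over $K_0$ during $[0,T]$. Such an $X$ is a \emph{witness} for $\gamma$. The set $\cL_T$ of loops of length $T$ is finite, since $\Gamma$ acts properly.

\begin{proposition}\label{pr:horse}
Let $\rho$ be small enough. For all large $T$ the following holds.
\begin{enumerate}
\item For $\gamma\in\cL_T$ we have $\gamma\ov U\subset U$ and $\gamma^{-1}\ov S\subset S$.
\item If $W=([x],[y])\in\Sigma$ and $x\in\gamma\ov U$, then the orbit of $W$ stays $O(\rho)$-close to that of any witness for $\gamma$ during $[0,T]$. At a time $T+O(\rho)$ it meets $\gamma\Sigma$ at the point $\gamma f(W)$, where
$$
f([x],[y])=([\gamma^{-1}x],[\gamma^{-1}y]).
$$
\item The cones $\gamma\ov U$, $\gamma\in\cL_T$, are pairwise disjoint, and so are the cones $\gamma^{-1}\ov S$.
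\item The family $\cL_T$ is spanning.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $X$ be a witness. By \eqref{eq:contract},
\begin{equation}\label{eq:chain}
\gamma U=U(\gamma Z,\rho)\subset U(g_TX,C_1\rho)\subset U\big(X,\tfrac\rho{2C_1}\big)\subset U\big(Z,\tfrac\rho2\big).
\end{equation}
The inclusion for $S$ is symmetric.

(2) We have $x\in\ov U(g_TX,C_1\rho)$ and $y\in\ov S(X,C_1\rho)$. So, multiplying $x$ and $y$ by scalars $1+O(\rho)$, we obtain a surface $X+(v,w)$ with $e^T\|v\|_{g_TX}\le C_1\rho$ and $\|w\|_X\le C_1\rho$. Now apply \eqref{eq:shadow}. At time $T$ the orbit is $O(\rho)$-close to $\gamma Z$, and its two periods lie in $\gamma\ov U$ and $\gamma\ov S$. It therefore crosses $\gamma\Sigma$ as stated.

(3) If $x\in\gamma\ov U\cap\gamma'\ov U$, then by (2) the orbit of $([x],[y_0])$ is $O(\rho)$-close to both $\gamma Z$ and $\gamma'Z$ at time $T$. Hence $\gamma=\gamma'$. For the cones $\gamma^{-1}\ov S$ argue backwards in time.

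(4) Choose points $Z_i=(x_i,y_i)$, $1\le i\le h$, within $\rho/(4C_1)$ of $Z$, such that $(x_i)$ and $(y_i)$ are both bases of $V$. The flow is mixing for $\mu$ by the Howe--Moore theorem. Together with the ergodic theorem, this gives for large $T$ a segment of length $T$ that starts arbitrarily close to $Z_i$, ends arbitrarily close to some $\gamma_iZ_i$, and spends an arbitrarily long time over $K_0$. By \eqref{eq:contract}, the cones $\gamma_i\ov U$ and $\gamma_i^{-1}\ov S$ are then arbitrarily close to the rays of $x_i$ and $y_i$. So no hyperplane meets all the former, and none meets all the latter.
\end{proof}

By (1), each loop strictly contracts the Hilbert metric of $\PP U$, and its inverse contracts that of $\PP S$. Thus $f$, on its maximal invariant set, is conjugate to the full shift on $\cL_T$. A probability vector $p$ gives the $f$-invariant Bernoulli measure $m^u\times m^s$. Let $\bar t=T+O(\rho)$ be its mean return time.

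The suspension maps to $M$ with bounded multiplicity, because an orbit meets $\Sigma$ only boundedly often in time $T+1$. By Abramov's formula, the image measure $\nu_p\in\cE$ has entropy
\begin{equation}\label{eq:abramov}
h(\nu_p)=H(p)/\bar t,\qquad H(p)=-\sum p_\gamma\log p_\gamma .
\end{equation}
Both $h(\nu_p)$ and $\nu_p(\vfi)$ are continuous in $p$.

\subsection{Counting loops}

Let $\eta>0$. Constants in $O(\eta)$ will be absolute. Choose $\rho$ so small that $\vfi$ varies by less than $\eta$ over the distances $O(\rho)$ above. For $\gamma\in\cL_T$ let $a(\gamma)$ be the value of $A_T$ at some witness. By Proposition~\ref{pr:horse}(2), changing the witness changes $a(\gamma)$ by $O(\eta)$, and for large $T$
\begin{equation}\label{eq:mean}
\nu_p(\vfi)=\sum p_\gamma\,a(\gamma)+O(\eta).
\end{equation}

Let $K\subset M$ be compact. Cover it by finitely many balls of a small radius $r$, and choose lifts $B_i\subset\widetilde M$. To each point of $K\cap g_{-T}K$ assign a \emph{type} $(i,j,\gamma)$, such that its lifted orbit goes from $B_i$ to $\gamma B_j$ in time $T$. For $E\subset K\cap g_{-T}K$ let $N(E)$ be the number of types occurring in $E$.

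\begin{lemma}\label{le:types}
If $r$ is small enough in terms of $K$ and $\rho$, there are $C$ and $L'$ such that for all large $T$ and all Borel sets $E\subset K\cap g_{-T}K$:
\begin{enumerate}
\item $\mu(E)\le Ce^{-hT}N(E)$;
\item if $|A_T-\alpha|\le\eta$ on $E$, then at least $N(E)/C$ loops $\gamma\in\cL_{T+L'}$ satisfy $a(\gamma)=\alpha+O(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take the points of type $(i,j,\gamma)$ and multiply them by all scalars in $[1,2]$. The coordinate $y$ lies in a fixed bounded set, and $x$ lies in the image of a fixed bounded set under $e^{-T}\gamma$. Since $|\det\gamma|=1$, the volume is at most $Ce^{-hT}$.

(2) Some pair $(i,j)$ accounts for a fixed proportion of the types. By mixing and the ergodic theorem there are two segments of length $L'/2$, with $L'$ independent of $i,j$, as follows. The first goes from the $r$-ball about $Z$ to a translate of $B_i$. The second goes from $B_j$ to a translate of the $r$-ball about $Z$. Each spends time at least $L$ over the ball of radius $1/2$ about $Z$.

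Attach these two segments to a segment of type $(i,j,\gamma)$ coming from $E$, using Lemma~\ref{le:product}(1) twice. For small $r$ the result is a witness for a loop $\beta\gamma\beta'$ of length $T+L'$, where $\beta,\beta'\in\Gamma$ do not depend on $\gamma$. Its average is $\alpha+O(\eta)$ for large $T$, and distinct $\gamma$ give distinct loops.
\end{proof}

\begin{proposition}\label{pr:approx}
Let $\nu_0,\nu_1\in\cE$ and $\epsilon>0$. There are a spanning horseshoe and positive probability vectors $p_0,p_1$ on it such that, for all $\lambda\in[0,1]$ and $p=(1-\lambda)p_0+\lambda p_1$,
\begin{gather*}
\big|\nu_p(\vfi)-(1-\lambda)\nu_0(\vfi)-\lambda\nu_1(\vfi)\big|<\epsilon,\\
h(\nu_p)>(1-\lambda)h(\nu_0)+\lambda h(\nu_1)-\epsilon .
\end{gather*}
In particular, $I$ is convex.
\end{proposition}

\begin{proof}
Take $\eta$ much smaller than $\epsilon$, and let $K$ be the union of the two supports. Let $E_i$ be the set of points in the support of $\nu_i$ with $|A_T-\nu_i(\vfi)|\le\eta$. Then $\nu_i(E_i)\ge1/2$ for large $T$.

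By Lemma~\ref{le:product}(2), $E_i$ is covered by $N(E_i)$ Bowen balls of length $T$ and radius $Cr$. Katok's entropy formula \cite[Theorem 1.1]{Kat} therefore gives $N(E_i)\ge e^{(h(\nu_i)-\eta)T}$, for small $r$ and all large $T$.

Let $p_i$ be uniform on the loops that Lemma~\ref{le:types}(2) provides for $E_i$, and perturb it slightly to make it positive on all of $\cL_{T+L'}$. The two estimates follow from \eqref{eq:abramov}, \eqref{eq:mean} and the concavity of $H$. The convexity of $I$ then follows from \eqref{eq:I}.
\end{proof}

\section{Dimension of Bernoulli measures on a horseshoe}\label{sec:dim}

Here we prove Theorem~\ref{thm:C}. Put $n=h-1$. The linear form $\Omega(\cdot,y_0)+\Omega(x_0,\cdot)$ is positive on $\ov U$ and on $\ov S$, so it defines an affine chart $\RR^n\subset\PP V$ containing the supports of $m^u$ and $m^s$. These supports are disjoint, because $\Omega(x,y)>0$ for $x\in\ov U$ and $y\in\ov S$. In this section $x$ and $y$ also denote points of this chart, and
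$$
\pi_y(x)=\frac{x-y}{|x-y|}
$$
is the radial projection from $y$.

\subsection{Two known results}

\begin{theorem}[Ledrappier--Young {\cite[Theorem C$'$, \S7.3, Lemma 11.3.1]{LY}}]\label{thm:LY}
\begin{enumerate}
\item Let $m$ be an ergodic measure for a $C^2$ diffeomorphism of a closed manifold, with positive exponents $\chi_1>\dots>\chi_k$ of multiplicities $d_i$. Let $W^i$ be the unstable foliation corresponding to the first $i$ exponents. The conditional measures on $W^i$ are exact dimensional, of constant dimension $\delta_i$. The numbers $e_i=\delta_i-\delta_{i-1}$, where $\delta_0=0$, lie in $[0,d_i]$, and the entropy of $m$ is $\sum\chi_ie_i$.
\item Let $m$ be a probability measure on $\RR^a\times\RR^b$ and $\pi$ the projection to $\RR^a$. Suppose that the conditional measures on the fibres have lower local dimension at least $\delta$ almost everywhere. Then, at almost every $z$, the lower local dimension of $m$ is at least $\delta$ plus that of $\pi_*m$ at $\pi z$.
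\end{enumerate}
\end{theorem}

An $r$-tube is the $r$-neighbourhood of a line.

\begin{theorem}[Radial projections {\cite{OSW,Ren}}]\label{thm:Ren}
Let $0<\sigma<s\le n-1$, and let $m,m'$ be nonzero finite measures on $\RR^n$ with disjoint compact supports. Suppose there are $C,c>0$ such that, for all $r$, each of them gives mass at most $Cr^s$ to every $r$-ball and at most $Cr^c$ to the $r$-neighbourhood of every affine hyperplane. Then there are $C'$ and a Borel set $Q$ with $(m'\times m)(Q)>0$ such that
$$
m\{x\in\mathcal T:(y,x)\in Q\}\le C'r^\sigma
$$
for every $y$ in the support of $m'$, every $r$, and every $r$-tube $\mathcal T$ through $y$.
\end{theorem}

For $n=2$ this is the theorem of Orponen, Shmerkin and Wang \cite{OSW}. In general it is a special case of Ren's theorem \cite[Theorem 1.13]{Ren}, with $k=\lceil s\rceil$. That theorem also discards the pairs lying in a thin neighbourhood of a $k$-plane that carries substantial mass. Under our hypothesis on hyperplanes there are no such pairs.

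\subsection{Hyperplanes and horocycles}

\begin{lemma}\label{le:hyper}
There are $C,c>0$ such that $m^u$ and $m^s$ give mass at most $Cr^c$ to the $r$-neighbourhood of every hyperplane.
\end{lemma}

\begin{proof}
Fix a Euclidean norm on $V$, and let $D>1$ bound the norms of all $\gamma^{\pm1}$, $\gamma\in\cL$. By the spanning property and compactness, there is $c_0>0$ such that every nonzero linear form $\ell$ admits a letter $\gamma(\ell)\in\cL$ with
$$
|\ell(v)|\ge c_0\|\ell\|\,|v|\qquad\text{for }v\in\gamma(\ell)\ov U.
$$
Let $w=\gamma_0\cdots\gamma_{j-1}$. If the next letter is $\gamma_j=\gamma(\ell\circ w)$, then $|\ell(v)|\ge c_0D^{-2j}\|\ell\|\,|v|$ on $w\gamma_j\ov U$.

Hence a point with $|\ell(v)|<c_0D^{-2k}\|\ell\|\,|v|$ must avoid, at each of its first $k$ steps, one letter determined by the previous ones. This has probability at most $(1-\min p_\gamma)^k$, which proves the bound for $m^u$. The proof for $m^s$ is the same.
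\end{proof}

\begin{lemma}\label{le:fibres}
The measures $m^u$ and $m^s$ are exact dimensional, of dimensions $\delta^u,\delta^s\le n-\Delta/2$. For $m^s$-almost every $y$, the conditional measures of $m^u$ on the fibres of $\pi_y$ have local dimension at least $1-\Delta/2$ almost everywhere. The same holds with the two measures exchanged.
\end{lemma}

\begin{proof}
The map $f$ sends the disjoint convex cells $\PP(\gamma\ov U)\times\PP\ov S$ to the disjoint convex cells $\PP\ov U\times\PP(\gamma^{-1}\ov S)$, and it is smooth near each of them. It preserves orientation, since the same linear map acts on both factors. So it extends to a diffeomorphism of the sphere $S^{2n}$, and Theorem~\ref{thm:LY}(1) applies to $m^u\times m^s$.

We compute the exponents. Let $W\in\Sigma$ be a point of the horseshoe, with periods $(x,y)$, and let $t$ be its $k$-th return time. The tangent space to the first factor is
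$$
V/\RR x\simeq\{v:\Omega(v,y)=0\}=\RR y\oplus E,\qquad E=\{v:\Omega(v,y)=\Omega(x,v)=0\}.
$$
This splitting is invariant, and the image of $v$ under $Df^k$ has norm comparable to $e^t\|v\|_{g_tW}$.

For $v=y$ this equals $e^{2t}\|e^{-t}y\|_{g_tW}$, which is comparable to $e^{2t}$. For $v\in E$ both inequalities of (H3) apply. Since the orbit stays in a compact set, they show that the growth lies between $e^{ct}$ and $e^{(2-c)t}$, up to constants, for some $c>0$. Finally, on $V$ the return acts with determinant $\pm e^{ht}$, and it takes $x$ to a vector of comparable size. So the Jacobian on $V/\RR x$ is comparable to $e^{ht}$.

The second factor is contracted, by symmetry. Thus the positive exponents are those of the first factor, and
$$
\chi_1=2\bar t,\qquad d_1=1,\qquad\sum d_i=n,\qquad\sum\chi_id_i=h\bar t .
$$
The local unstable manifolds are the slices $y=\mathrm{const}$, with conditional measure $m^u$. The lines through $y$ form an invariant foliation of these slices, tangent to the top Oseledets direction. So they are the local leaves of $W^1$.

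By Theorem~\ref{thm:LY}(1) and \eqref{eq:abramov},
$$
\sum\chi_i(d_i-e_i)=h\bar t-H(p)=\Delta\bar t ,
$$
and all terms of the sum are nonnegative. Keeping only the first term gives $\delta_1=e_1\ge1-\Delta/2$. Using $\chi_i\le2\bar t$ gives $n-\delta^u=\sum(d_i-e_i)\ge\Delta/2$. For $m^s$, apply the same argument to $f^{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

Put $\delta=1-\Delta/2>0$ and
$$
\tau=\min\{\delta^u,\delta^s,n-1\}.
$$
We claim that
\begin{equation}\label{eq:gain}
\delta^u\ge\tau+\delta\qquad\text{and}\qquad\delta^s\ge\tau+\delta .
\end{equation}
If $\tau=0$, this follows directly from Lemma~\ref{le:fibres} and Theorem~\ref{thm:LY}(2). Otherwise take $0<\sigma<s<\tau$.

By exact dimensionality we can restrict $m^u$ and $m^s$ to compact sets of positive measure, so that the restrictions give mass at most $Cr^s$ to $r$-balls. By Lemma~\ref{le:hyper}, Theorem~\ref{thm:Ren} applies to these restrictions. Hence, for a set of $y$ of positive $m^s$-measure, there is a nonzero measure $m_y\le m^u$ such that $(\pi_y)_*m_y$ gives mass at most $Cr^\sigma$ to $r$-balls.

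The measure $(\pi_y)_*m_y$ is absolutely continuous with respect to $(\pi_y)_*m^u$. By the differentiation theorem, the two have the same lower local dimension at $(\pi_y)_*m_y$-almost every point. So $(\pi_y)_*m^u$ has lower local dimension at least $\sigma$ on a set of positive measure.

Choose such a $y$ for which the conclusion of Lemma~\ref{le:fibres} also holds. Theorem~\ref{thm:LY}(2), applied in polar coordinates centred at $y$, gives $\delta^u\ge\sigma+\delta$. Now let $\sigma\to\tau$. Exchanging the two measures proves the other half of \eqref{eq:gain}.

Since $\delta>0$, \eqref{eq:gain} shows that neither $\delta^u$ nor $\delta^s$ equals $\tau$. Therefore $\tau=n-1$, and \eqref{eq:gain} reads $\delta^u,\delta^s\ge n-\Delta/2$. The reverse inequalities are in Lemma~\ref{le:fibres}. \qed

\section{Large deviations on a Teichm\"uller disk}\label{sec:disk}

\subsection{Reduction to horocycles}

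For $|\theta|\le\pi/4$, the rotation $r_\theta$ equals $u_{\tan\theta}$ multiplied on the left by a bounded lower triangular matrix. Since $\vfi$ is bounded and uniformly continuous, $A_T(r_\theta X)-A_T(u_{\tan\theta}X)\to0$ uniformly. As $\mu$ is invariant under rotations, it suffices to prove the upper bounds for the arcs $\{u_sX:0\le s\le1\}$, and the lower bounds for the arcs $\{u_sX:|s|\le1\}$.

Likewise, since $g_tu_s=u_{e^{2t}s}g_t$, we have
\begin{equation}\label{eq:local}
\sup\big\{|A_T(u_sX)-A_{T'}(X)|:\ X\in M,\ |s|\le e^{-2T},\ |T-T'|\le1\big\}\xrightarrow[T\to\infty]{}0 .
\end{equation}

\subsection{The upper bound}

We need two non-divergence estimates. The first is due to Athreya \cite{Ath} and rests on \cite{EMas}; see also \cite{AAE} for horocycles. The second is due to Minsky and Weiss \cite[Theorem 6.3]{MW}.
\begin{itemize}
\item[(N1)] For each $\eta>0$ there is a compact set $K_\eta$ such that, for $Y$ in any compact set $K'$ and all $t_1\ge0$,
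$$
\big|\{s\in[0,1]:g_tu_sY\notin K_\eta\text{ for all }t\in[0,t_1]\}\big|\le C(K',\eta)\,e^{-(1-\eta)t_1}.
$$
\item[(N2)] For each $c>0$ there is a compact set $K_c'$ with the following property. If every saddle connection has length at least $c$ somewhere on a horocycle arc, then at least half of the arc lies in $K_c'$.
\end{itemize}

The next lemma says that the last excursion to infinity can be closed up at small exponential cost. Write $F_\eta$ for the closed $\eta$-neighbourhood of $F$.

\begin{lemma}\label{le:close}
For $\eta>0$ and a compact set $K_1$ there are a compact set $K_2$ and a constant $C$ such that, for $X\in K_1$, closed $F$ and all large integers $T$,
\begin{multline*}
\big|\{s\in[0,1]:A_T(u_sX)\in F\}\big|\\
\le CTe^{\eta T}\big|\{s\in[0,1]:A_T(u_sX)\in F_{4\eta},\ g_Tu_sX\in K_2\}\big|.
\end{multline*}
\end{lemma}

\begin{proof}
Let $K$ be a compact set containing $K_\eta$, $u_{[0,1]}K_1$ and $\{|\vfi|\ge\eta\}$. For $s\in[0,1]$ let $t(s)$ be the last time in $[0,T]$ at which $g_tu_sX\in K$, and put $k(s)=\min\{T,\lfloor t(s)\rfloor+1\}$.

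Fix an integer $k\le T$ and put $t_1=T-k$. Divide $[0,1]$ into $\lceil e^{2k}\rceil$ equal intervals. Let $J$ be one of them containing a point $s_*$ with $k(s_*)=k$ and $A_T(u_{s_*}X)\in F$. Then $g_ku_JX$ is a horocycle arc of length between $1/2$ and $1$, contained in a fixed compact set $K'$. Let $Y$ be its initial point. By (N1),
\begin{equation}\label{eq:bad}
|\{s\in J:k(s)=k\}|\le Ce^{-(1-\eta)t_1}|J| .
\end{equation}

Directions of saddle connections are dense and $K'$ is compact. So there is $s_0\in(0,1/4)$ such that $u_{s_0}Y$ has a vertical saddle connection of length at most $C$. Consider $s\in[s_0,s_0+e^{-t_1}/4]$. On $g_tu_sY$ this saddle connection has length at most $C(e^{t-t_1}+e^{-t})$. Hence $g_tu_sY\notin K$ for all $t\in[0,t_1]$ outside a set of bounded length.

Now take any saddle connection of $u_{s_0}Y$, with holonomy $(a,b)$. At the two ends of the arc $\{g_{t_1}u_sY\}$ its horizontal components are $e^{t_1}a$ and $e^{t_1}a+b/4$. One of these has modulus at least $\max\{|a|,|b|/8\}$, which is bounded below in terms of $K'$. By (N2), half of this arc lies in a fixed compact set $K_2$.

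We have found a subset $J'\subset J$ with $|J'|\ge e^{-t_1}|J|/8$ whose orbits are in $K_2$ at time $T$. Compare such an orbit with that of $u_{s_*}X$. On $[0,k]$ the integrals of $\vfi$ differ by at most $\eta k+C$, by uniform continuity. On $[k,T]$ both orbits have $|\vfi|<\eta$, except during a bounded time. So $A_T(u_sX)\in F_{4\eta}$ for $s\in J'$ when $T$ is large.

By \eqref{eq:bad}, $|\{s\in J:k(s)=k\}|\le Ce^{\eta T}|J'|$. Summing over $J$ and $k$ proves the lemma.
\end{proof}

\begin{proposition}\label{pr:upper}
Let $K_1$ be compact, $F$ closed and $b<\inf_FI$. For all large integers $T$,
$$
\int_{K_1}\big|\{s\in[0,1]:A_T(u_sX)\in F\}\big|\,d\mu(X)\le e^{-bT}.
$$
\end{proposition}

\begin{proof}
We may assume that $F$ is compact. By \eqref{eq:I} we can choose $\eta$ so small that every $\nu\in\cE$ whose mean $\nu(\vfi)$ is within $O(\eta)$ of $F$ satisfies $h-h(\nu)>b+3\eta$.

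Apply Lemma~\ref{le:close} and the invariance of $\mu$ under $u_s$. With $K=K_2\cup u_{[0,1]}K_1$, the integral is at most $CTe^{\eta T}$ times the measure of
$$
\{Y\in K\cap g_{-T}K:A_T(Y)\in F_{4\eta}\}.
$$
Split this set into a bounded number of pieces $E$, on each of which $A_T$ varies by at most $\eta$.

If $E\neq\emptyset$, let $p$ be uniform on the loops given by Lemma~\ref{le:types}(2). By \eqref{eq:mean}, $\nu_p(\vfi)$ is within $O(\eta)$ of $F$. By \eqref{eq:abramov},
$$
\log N(E)\le h(\nu_p)T+C\le(h-b-3\eta)T+C.
$$
Lemma~\ref{le:types}(1) now gives $\mu(E)\le Ce^{-(b+3\eta)T}$, and the proposition follows.
\end{proof}

By Markov's inequality and the Borel--Cantelli lemma, for almost every $X$ we have
\begin{equation}\label{eq:upper}
\big|\{s\in[0,1]:A_T(u_sX)\in F\}\big|\le T^2e^{-bT}
\end{equation}
for all large integers $T$. We may assume that this holds simultaneously for all intervals $F$ with rational endpoints and all rational $b<\inf_FI$.

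\subsection{The lower bound}

\begin{lemma}\label{le:slice}
Let $O\times O'\subset V\times V$ be a small convex period chart, let $t>0$, and let $E\subset O$ be a Borel set with $\dim E>h-1+t$. Then the points $(x,y)\in O\times O'$ with
$$
\dim\{s\in[-1,1]:x+sy\in E\}\ge t
$$
contain a set of positive measure.
\end{lemma}

\begin{proof}
Replace $E$ by a compact subset of positive and finite $(h-1+t)$-dimensional Hausdorff measure. The dimension of the slice is then a Borel function of $(x,y)$. By the Marstrand--Mattila theorem \cite[Theorem 10.10]{Mat}, for almost every $y$ the lines parallel to $y$ that meet $E$ in dimension $t$ form a set of positive measure. Since $O$ is small, only parameters $|s|\le1$ occur. The lemma follows by Fubini's theorem.
\end{proof}

\begin{proposition}\label{pr:lower}
In the setting of Theorem~\ref{thm:C}, put $\alpha=\nu_p(\vfi)$. Then for $\mu$-almost every $X$,
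$$
\dim\{s\in[-1,1]:A_T(u_sX)\to\alpha\}\ge1-\Delta/2 .
$$
Moreover, $\{X\in M:A_T(X)\to\alpha\}$ has codimension at most $\Delta/2$.
\end{proposition}

\begin{proof}
By the ergodic theorem and the last statement of Lemma~\ref{le:product}, for $m^u$-almost every $[x]$ we have $A_T(x,y)\to\alpha$ for all $y$ near $y_0$. Let $E$ be the set of vectors near $x_0$ lying on these rays. By Theorem~\ref{thm:C}, $\dim E\ge h-\Delta/2$. Taking the product with a neighbourhood of $y_0$ gives the second assertion.

Let $0<t<1-\Delta/2$. By Lemma~\ref{le:slice} and scale invariance, there is a set $B\subset M$ with $\mu(B)>0$ such that
$$
\dim\{s\in[-1,1]:A_T(u_sY)\to\alpha\}\ge t\qquad\text{for }Y\in B.
$$
By ergodicity, almost every $X$ has $g_{t_0}X\in B$ for some $t_0>0$. Since $u_sg_{t_0}=g_{t_0}u_{e^{-2t_0}s}$, the same inequality holds for $X$. Now let $t\to1-\Delta/2$.
\end{proof}

\subsection{The rates}

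\begin{proof}[Proof of Theorem~\ref{thm:A}]
Convexity was proved in Proposition~\ref{pr:approx}. Let $F$ be a closed interval containing $\mu(\vfi)$ in its interior. By the ergodic theorem, the integral in Proposition~\ref{pr:upper} tends to $\mu(K_1)$, so $\inf_FI=0$. Lower semicontinuity gives $I(\mu(\vfi))=0$.

(1) We may take $F$ compact. Let $b<\inf_FI$ be rational, and cover a neighbourhood of $F$ by finitely many closed rational intervals on which $\inf I>b$. Then \eqref{eq:upper} and \eqref{eq:local} give the bound on the limit superior.

If some $s$ has $A_T(u_sX)\in F$, then by \eqref{eq:local} an interval of length $e^{-2T}$ has its averages in that neighbourhood. For $b>2$ and large $T$ this contradicts \eqref{eq:upper}.

(2) It suffices to treat a rational open interval $G$ and a rational $b$ with $\inf_GI<b<2$. By \eqref{eq:I} and Proposition~\ref{pr:approx}, there are a spanning horseshoe and a positive vector $p$ with $\alpha=\nu_p(\vfi)\in G$ and $\Delta<b$. By Proposition~\ref{pr:lower}, for almost every $X$,
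\begin{equation}\label{eq:lower}
\dim\{s\in[-1,1]:A_T(u_sX)\to\alpha\}>1-b/2 .
\end{equation}

Choose $\epsilon>0$ with $[\alpha-2\epsilon,\alpha+2\epsilon]\subset G$. Hausdorff dimension is stable under countable unions. So there are $T_0$ and a set $D\subset[-1,1]$ with $\dim D>1-b/2$, on which $|A_T(u_sX)-\alpha|<\epsilon$ for all $T\ge T_0$.

The lower box dimension of $D$ is at least $\dim D$. Hence, for all large $T$, the $e^{-2T}$-neighbourhood of $D$ in $[-1,1]$ has measure at least $e^{-bT}$. By \eqref{eq:local}, $A_T(u_sX)\in G$ on this neighbourhood. This proves (2).

Finally, since $I$ is convex and has a zero, every open set meeting $\{I\le2\}$ also meets $\{I<2\}$. So (1) and (2) together are the stated large deviation principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $F$ be a closed rational interval and $b<\min\{2,\inf_FI\}$ a rational number. Suppose that $A_T(u_sX)$ has a limit point in the interior of $F$. By \eqref{eq:local}, for infinitely many integers $T$ the point $s$ lies in a cell of the partition of $[0,1]$ into $\lceil e^{2T}\rceil$ equal intervals on all of which $A_T\in F$. By \eqref{eq:upper} there are at most $2T^2e^{(2-b)T}$ such cells. So these parameters $s$ form a set of dimension at most $1-b/2$.

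This gives the upper bound in (1), by writing $G$ as a countable union of intervals. It also gives the upper bound for directions in (2), by letting $F$ shrink to $\alpha$. The lower bound in (1) is \eqref{eq:lower}.

For the lower bounds in (2), let $\epsilon>0$ satisfy $I(\alpha)+2\epsilon<2$. The convex function $I$ is continuous near $\alpha$. So there are $\nu_0,\nu_1\in\cE$ with
$$
\nu_0(\vfi)<\alpha<\nu_1(\vfi),\qquad h-h(\nu_i)<I(\alpha)+\epsilon .
$$
Apply Proposition~\ref{pr:approx} with a sufficiently small error. By the intermediate value theorem there is a positive vector $p$ with $\nu_p(\vfi)=\alpha$ exactly, and with $\Delta<I(\alpha)+2\epsilon$. Proposition~\ref{pr:lower} gives both lower bounds on letting $\epsilon\to0$.

It remains to bound the dimension of the level set in $M$ from above. By Lemma~\ref{le:product}, in a small chart $O\times O'$ the cone over the level set has the form $E\times O'$, with $E$ Borel. If $\dim E>h-I(\alpha)/2$, then Lemma~\ref{le:slice} gives a set of surfaces of positive measure that violate the upper bound for directions. Hence $\dim E\le h-I(\alpha)/2$, and the codimension is at least $I(\alpha)/2$.
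\end{proof}

\end{document}
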